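\documentclass[11pt]{article}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb,enumerate,hyperref}

\newtheorem{mydef}{Definition}[section]
\newtheorem{thm}[mydef]{Theorem}
\newtheorem{prop}[mydef]{Proposition}
\newtheorem{lem}[mydef]{Lemma}
\newtheorem{cor}[mydef]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[mydef]{Remark}
\newtheorem*{notations}{Notations}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Qb}{\bar{\mathbb{Q}}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\mult}{\operatorname{mult}}

\title{Galois special subvarieties and compatible Tate tensors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Kreutz proved that a weakly non-factor subvariety of the base of a smooth projective family is special if and only if it is $\ell$-Galois special for all $\ell$. For families of abelian varieties we prove an equivalence of this kind for all subvarieties, including points, when the Tate tensors cutting out the subvariety are required to have a common de Rham realization over $\Qb$. It follows from a theorem on arbitrary abelian varieties over number fields: a system of $\ell$-adic Tate tensors with a common de Rham realization comes from a Hodge tensor. As an application, the Mumford-Tate conjecture for an abelian variety is equivalent to the statement that the de Rham incarnations of its $\ell$-adic Galois groups come from one group over $\Qb$.
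\end{abstract}

\tableofcontents

\section*{Introduction}
\addcontentsline{toc}{section}{Introduction}

Let $A$ be an abelian variety over $\Qb\subset\C$. Its first homology has three realizations.
\begin{enumerate}[(i)]
\item The Betti realization $V$ is a $\Q$-Hodge structure, with Mumford-Tate group $G$.
\item The $\ell$-adic realization $V_\ell=V\otimes\Q_\ell$ is a Galois representation. We write $G_\ell$ for the identity component of the Zariski closure of its image.
\item The de Rham realization $V_{dR}$ is a filtered $\Qb$-vector space.
\end{enumerate}
Every embedding $w:\Qb\to\Qb_\ell$ gives a comparison isomorphism
$$c_w:V_\ell\otimes_{\Q_\ell}B_{dR}\overset{\sim}{\longrightarrow}V_{dR}\otimes_{\Qb,w}B_{dR}.$$
Tensors fixed by $G$ are called Hodge tensors, and tensors fixed by $G_\ell$ are called Tate tensors. The Mumford-Tate conjecture predicts that $G_\ell=G\otimes\Q_\ell$; see \cite{Pink} and \cite{Vasiu} for known cases. We are interested in Tate tensors that fit together as $\ell$ varies.

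\begin{mydef}\label{deftensor}
A \emph{compatible Tate tensor} on $A$ consists of a tensor $t_{dR}\in V_{dR}^{\otimes}$ and, for almost all $\ell$, a Tate tensor $t_\ell\in V_\ell^{\otimes}$ such that $c_w(t_\ell)=t_{dR}$ for every $w:\Qb\to\Qb_\ell$.
\end{mydef}

The definition makes no reference to the complex manifold $A(\C)$. By theorems of Deligne and Blasius, every Hodge tensor gives a compatible Tate tensor.

\subsection*{Galois special subvarieties}

Let $\mathcal X\to S$ be a smooth projective family over a number field. A subvariety $Z\subset S$ has a generic Mumford-Tate group $G_Z$, a generic absolute Mumford-Tate group $G_Z^{AH}$, generic $\ell$-adic Galois groups $G_{\ell,Z}$ and a connected monodromy group $H_Z$. Following \cite{Kreutz}, it is called special, absolutely special or $\ell$-Galois special if it cannot be enlarged without enlarging $G_Z$, $G^{AH}_Z$ or $G_{\ell,Z}$ respectively. It is weakly non-factor, in the sense of \cite{KOU}, if $H_Z$ is never a strict normal subgroup of $H_Y$ for $Y\supset Z$.

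\begin{thm}[Kreutz \cite{Kreutz}]\label{kreutz}
If $Z$ is weakly non-factor, then $Z$ is special if and only if it is $\ell$-Galois special for all $\ell$, if and only if it is absolutely special.
\end{thm}

The proof shows that all three conditions are then conditions on monodromy, and it gives no information on points. We treat all subvarieties when $\mathcal X\to S$ is a family of abelian varieties.

We say that a set of $\ell$-adic tensors at a point $z\in Z(\Qb)$ \emph{cuts out} $Z$ if $Z$ is maximal among the subvarieties $Y\ni z$ such that $G_{\ell,Y}$ fixes them. For a family of abelian varieties the groups $G_{\ell,Z}$ are reductive, so $Z$ is $\ell$-Galois special exactly when it is cut out by finitely many $\ell$-adic Tate tensors.

\begin{mydef}\label{defGs}
A subvariety $Z\subset S$ is \emph{Galois special} if there are finitely many compatible Tate tensors at a point of $Z(\Qb)$ whose $\ell$-adic components cut out $Z$ for almost all $\ell$.
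\end{mydef}

\begin{thm}[see Section \ref{secGs}]\label{mainthm}
Let $\mathcal X\to S$ be a family of abelian varieties over a number field. For every subvariety $Z\subset S$, the following are equivalent:
\begin{enumerate}[(i)]
\item $Z$ is special;
\item $Z$ is Galois special;
\item $Z$ is absolutely special.
\end{enumerate}
\end{thm}

In particular the whole Hodge locus, with its isolated points, is the union of the strict Galois special subvarieties. Here $G_S^{der}$ need not be simple. The new implication is (ii)$\implies$(i), and it follows from a theorem on a single fiber.

\begin{thm}[see Section \ref{secGs}]\label{tensors}
On any abelian variety over $\Qb$, every compatible Tate tensor comes from a Hodge tensor.
\end{thm}

For endomorphisms this follows from Faltings' theorem \cite{Faltings}. In general it is predicted both by the Mumford-Tate conjecture and by the conjecture of Ogus \cite{Ogus} on de Rham tensors fixed by almost all crystalline Frobenii. The closest earlier work we know is that of Tang \cite{Tang}, who proved cases of the latter conjecture under assumptions on $A$, using Bost's algebraicity theorem \cite{Bost} and known cases of the former. Theorem \ref{tensors} asks more of the tensor than Ogus does, but it makes no assumption on $A$.

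\subsection*{Applications to the Mumford-Tate conjecture}

Let $Z$ be defined over $\Qb$ and let $z\in Z(\Qb)$. Transporting $G_{\ell,Z}$ by $c_w$, Kreutz obtains a $\Qb_\ell$-group $G_{\ell-dR,Z}$ acting on the de Rham realization at $z$. We say that these groups are \emph{rational} if there is one $\Qb$-subgroup of $GL(V_{dR})$ whose base change along $w$ is $G_{\ell-dR,Z}$, for almost all $\ell$ and all $w:\Qb\to\Qb_\ell$.

\begin{thm}[see Section \ref{secMT}]\label{MT}
For a family of abelian varieties, the groups $G_{\ell-dR,Z}$ are rational if and only if $G_{\ell,Z}=G_Z\otimes\Q_\ell$ for all $\ell$. In that case the conclusion of Theorem \ref{kreutz} holds for $Z$.
\end{thm}

\begin{rem}
We do not prove that a subvariety which is $\ell$-Galois special for each $\ell$ separately is special. The expected implication from $\ell$-Galois special to special is equivalent to the Mumford-Tate conjecture for abelian varieties \cite{Kreutz}. By Theorem \ref{MT}, what remains to be shown is the rationality of the groups $G_{\ell-dR,Z}$. Our proof uses isogenies, and does not apply to general smooth projective families.
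\end{rem}

\subsection*{Local structure and strategy of the proof}

A compatible Tate tensor defines a formal germ in the moduli space of abelian varieties, of the kind studied in (\cite{Kreutz}, Section 4), which is now defined over a number field. The same holds at every isogenous point. For a prime $\ell$ with a place of degree one, about $\ell^d$ points that are $\ell$-isogenous to $A$ lie on the $\ell$-adic continuation of the germ, where $d$ is its dimension. They force an interpolation determinant to be $\ell$-adically small. The gain is proportional to $(\log\ell)/\ell$, and the sum of these gains diverges. If the tensor is not Hodge, we show that a suitable tower of level covers has enough modular forms to make the determinant non-zero. This contradicts the product formula.

Interpolation determinants are due to Laurent \cite{Laurent}, and the general scheme is that of the algebraicity criteria of Bost \cite{Bost} and Bost-Charles \cite{BC}. The congruences are a form of the Eichler-Shimura relation, close to the anticanonical tower of \cite{Scholze}. The multiplicative weights on isogenous points were suggested by the resonance method \cite{Sound}. Section \ref{secjets} is related to the work of Hwang-To \cite{HT} on Seshadri constants, and adapts the usual proof of the theorem of the fixed part to currents.

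\begin{notations}
Subvarieties are closed and irreducible. Their groups are computed on normalizations, and base points come with a choice of branch. Hodge tensors have type $(0,0)$. We identify systems indexed by primes if they agree at almost all primes. Absolute values are normalized by $|\ell|=1/\ell$, and $\breve\Z_\ell$ is the ring of Witt vectors of $\bar\F_\ell$.
\end{notations}

\section{Abelian varieties and their realizations}

In this section we state the group-theoretic form of our result and make some reductions.

\subsection{Compatible systems of groups}

We use the following known results. Parts (ii) and (iv) are recalled in (\cite{Vasiu}, 1.1).

\begin{thm}\label{known}
Let $A$ be an abelian variety over $\Qb$.
\begin{enumerate}[(i)]
\item (\cite{Deligne}, Theorem 2.11; \cite{Blasius}, Theorem 0.3) Hodge tensors are absolute Hodge, and their realizations form compatible Tate tensors. In particular $G_\ell\subset G\otimes\Q_\ell$.
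\item (Faltings) The group $G_\ell$ is reductive, and has the same commutant in $\End(V_\ell)$ as $G\otimes\Q_\ell$.
\item (\cite{Vasiu}, Theorem 1.3.1) The group $G_\ell$ contains the connected center of $G\otimes\Q_\ell$.
\item (Serre; Larsen-Pink, Tankeev) Over a suitable number field, the Galois group acts through $G_\ell(\Q_\ell)$ for all $\ell$. If $G_\ell=G\otimes\Q_\ell$ for one $\ell$, then this holds for all $\ell$.
\end{enumerate}
\end{thm}

\begin{mydef}
A \emph{compatible system} for $A$ consists of a $\Qb$-subgroup $M_{dR}\subset GL(V_{dR})$ and, for almost all $\ell$, a $\Q_\ell$-group $M_\ell$ with $G_\ell\subset M_\ell\subset GL(V_\ell)$, such that $c_w$ identifies $M_\ell$ with $M_{dR}$ for every $w:\Qb\to\Qb_\ell$.
\end{mydef}

By Theorem \ref{known}(i), the realizations of $G$ form a compatible system. Our main technical result is that it is the smallest one.

\begin{thm}\label{groups}
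For every compatible system, $G\otimes\Q_\ell\subset M_\ell$ for almost all $\ell$.
\end{thm}

\begin{lem}\label{reduction}
To prove Theorem \ref{groups}, it suffices to show that there is no abelian variety with a compatible system such that
\begin{itemize}
\item[$(*)$] $G$ is not a torus and, for almost all $\ell$, the group $M_\ell$ is a connected reductive subgroup of $G\otimes\Q_\ell$ containing no non-trivial connected normal $\Q$-subgroup of $G^{der}$.
\end{itemize}
\end{lem}
\begin{proof}
Intersections and identity components of compatible systems are compatible systems. So we may assume that $M_\ell$ is connected and contained in $G\otimes\Q_\ell$. By Theorem \ref{known}(ii) it generates the same semisimple subalgebra of $\End(V_\ell)$ as $G$, hence is reductive.

Let $N$ be the largest connected normal $\Q$-subgroup of $G^{der}$ contained in $M_\ell$. It does not depend on $\ell$. Indeed, the Lie algebra of a normal $\Q$-subgroup is the image of a Hodge projector on $\End(V)$, so the inclusion can be tested in the de Rham realization. If $N=G^{der}$, we conclude by Theorem \ref{known}(iii).

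Otherwise let $\bar G=(G/N)^{ad}$, and let $\bar h$ be the image of the Hodge structure of $A$ in the corresponding adjoint Shimura datum. By (\cite{DeligneSh}, Proposition 2.3.10) this is the adjoint of a datum of Hodge type, and by real approximation we may assume that $\bar h$ lifts to that datum. The lift is the Hodge structure of an abelian variety $A'$, which is defined over $\Qb$ by the theory of canonical models. Its Mumford-Tate group $G'$ has adjoint group $\bar G$, and the two maps from the Mumford-Tate group of $A\times A'$ to $\bar G$ coincide. This is the shifting process of (\cite{Vasiu}, 1.6).

In each realization, let $M'$ be the identity component of the preimage in $G'$ of the image of $M$ in $\bar G$. Theorem \ref{known}(i) for $A\times A'$ shows that $M'$ is a compatible system for $A'$. It satisfies $(*)$ by the maximality of $N$.
\end{proof}

\emph{From now until the end of Section \ref{secdet} we assume $(*)$ and look for a contradiction.}

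\subsection{Integral structures}

After an isogeny, $A$ is principally polarized, of dimension $g$. We fix a number field $K$ as in Theorem \ref{known}(iv), over which $A$, its polarization, a level $3$ structure and $M_{dR}$ are defined. We now regard $V_{dR}$ as a $K$-vector space, and write $T_\ell\subset V_\ell$ for the Tate module.

Fontaine's functor at one place makes the Hodge filtration $F\subset V_{dR}$ part of a filtration on all representations of $M_{dR}$. Hence it is split by a cocharacter of $M_{dR}$ (\cite{Saavedra}, IV.2.4), which we may assume to be defined over $K$. Let $E_1,\dots,E_d$ be a basis of the weight space of $\Lie M_{dR}$ that does not preserve $F$, and put
\begin{equation}\label{cell}
F(z)=(1+z_1E_1+\dots+z_dE_d)F .
\end{equation}
The $F(z)$ form an open subset of the orbit $M_{dR}\cdot F$ in the Lagrangian Grassmannian.

At a place $w$ above $\ell$, the Hodge-Tate cocharacter factors through $G_\ell$ \cite{Sen}. By the comparison $c_w$, its weights on $\Lie M_\ell$ and on $\Lie G$ are those of the Hodge cocharacter. If $d=0$, it is central in $M_\ell$, hence in $G$ by Theorem \ref{known}(ii), and $G$ is a torus. Therefore $d\ge1$.

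\begin{lem}\label{reductive}
For almost all $\ell$, the closure $\mathcal M_\ell$ of $M_\ell$ in $GL(T_\ell)$ is a reductive group scheme.
\end{lem}
\begin{proof}
Let $e_{dR}$ and $e_\ell$ be the orthogonal projectors of $\End(V_{dR})$ and $\End(V_\ell)$ onto $\Lie M_{dR}$ and $\Lie M_\ell$, for the trace form. They correspond under $c_w$, and $e_\ell$ is Galois invariant. The normalizer of the reductive group $M_{dR}$ fixes $e_{dR}$, so the $GL(V_{dR})$-orbit of $e_{dR}$ is closed by Luna's criterion \cite{Luna}. After inverting finitely many primes, this orbit spreads out to a closed subscheme onto which the orbit map is smooth and surjective, and $M_{dR}$ spreads out to a reductive group scheme.

The projectors are classes in $H^4(A^4)(2)$. At an unramified place of good reduction with $\ell>5$, integral \'etale and de Rham cohomology in degree $4$ correspond under the fully faithful functor of Fontaine-Laffaille (\cite{FL}, \cite{FM}). Thus $e_\ell$ is integral for almost all $\ell$. In integral bases it is a $\bar\Z_\ell$-point of the orbit, hence conjugate to $e_{dR}$ under $GL_{2g}(\bar\Z_\ell)$. So $\mathcal M_\ell$ becomes reductive over $\bar\Z_\ell$, and is reductive.
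\end{proof}

We call a prime $\ell>5$ \emph{good} if it is unramified in $K$, if $(*)$ and Lemma \ref{reductive} hold for $\ell$, and if at all places above $\ell$ the following hold: $A$ has good reduction, the $E_i$ are integral, and they span a direct summand of the tangent lattice of the Grassmannian at $F$. Almost all primes are good.

\begin{lem}\label{flags}
Let $\ell$ be good, and let $v$ be a place of $K$ of degree one above $\ell$. There is an $\mathcal M_\ell(\Z_\ell)$-orbit $\mathcal L_\ell$ of Lagrangian subspaces $\Lambda\subset T_\ell/\ell$ with the following properties.
\begin{enumerate}[(i)]
\item The preimage $T_\Lambda\subset T_\ell$ of $\Lambda$ is a translate of $T_\ell$ under $M_\ell(\Q_\ell)$. The lattices $T_\ell$ and $T_\Lambda$, for $\Lambda\in\mathcal L_\ell$, have pairwise distinct stabilizers in $\mathcal M_\ell(\Z_\ell)$.
\item Let $w$ lie above $v$, and let $\xi_w\subset T_\ell\otimes\mathcal O_{\C_\ell}$ be the kernel of the Hodge-Tate map to $\omega_{A^\vee}$. If $\ell$ is large, then $\#\mathcal L_\ell\le2\ell^d$, and at least $\ell^d/2$ of the $\Lambda$ are transversal to the reduction of $\xi_w$.
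\end{enumerate}
\end{lem}
\begin{proof}
Since $K_v=\Q_\ell$, the conjugacy class of the Hodge-Tate cocharacter in $M_\ell$ is defined over $\Q_\ell$. The group $\mathcal M_\ell$ is quasi-split, so the class contains a cocharacter $\mu$ over $\Z_\ell$. Write $T_\ell=T^0\oplus T^1$ for its Lagrangian weight spaces, where $T^1$ is conjugate to $\xi_w$. The orbit of $T^0$ is a flag scheme of relative dimension $d$. Let $\mathcal L_\ell$ be its set of $\F_\ell$-points, which is a single orbit by Lang's theorem.

We have $T^0+\ell T_\ell=\mu(\ell)T_\ell$. The stabilizers of the $\Lambda$ are proper parabolic subgroups of $\mathcal M_\ell(\F_\ell)$, and these are their own normalizers. This proves (i).

The reduction of $\xi_w$ is conjugate to $T^1/\ell$ over $\bar\F_\ell$. So the subspaces that are not transversal to it form a proper hyperplane section of the flag variety in its Pl\"ucker embedding. The degree is bounded in terms of $g$, so this section has $O(\ell^{d-1})$ rational points. As $\#\mathcal L_\ell=\ell^d+O(\ell^{d-1})$, we get (ii).
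\end{proof}

\section{Local structure at isogenous points}

We attach a formal germ to each point of a finite set of isogenous abelian varieties, and study its analytic continuation at all places.

\subsection{The points and their germs}

Let $X$ be the moduli scheme over $\Z[1/3]$ of principally polarized abelian varieties of dimension $g$ with level $3$ structure. Fix a good prime $\ell_0$. Let $X_n\to X$ be the level cover attached to the preimage of $\mathcal M_{\ell_0}(\Z/\ell_0^n)$ in $GSp(T_{\ell_0})$. It is finite \'etale away from $\ell_0$.

Let $\mathcal P$ be a finite set of good primes $\ell\ne\ell_0$, each with a chosen place $v_\ell$ of degree one, and large enough for Lemma \ref{flags}(ii). A subset of $\mathcal P$, together with a choice of $\Lambda\in\mathcal L_\ell$ for each $\ell$ in the subset, determines an isogeny $A_y\to A$. The Tate module of $A_y$ is $T_\Lambda$ at these primes and $T_\ell$ at all others. Let $\nu(y)$ be the product of the primes in the subset. We divide the induced polarization by $\nu(y)$ and transport the level structures. This gives points $y\in X(\Qb)$ and $y_n\in X_n(\Qb)$. Let $\Sigma$ be the set of these $y$.

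Different choices give different points. Indeed, an isomorphism between two of the $A_y$ is an element of $\End(A)\otimes\Q$, so it commutes with $M_\ell$, and Lemma \ref{flags}(i) applies. The Galois group of $K$ acts through $\mathcal M_\ell(\Z_\ell)$ for every good $\ell$. Hence it permutes $\Sigma$, preserves $\nu$, and satisfies $\sigma(y_n)=(\sigma y)_n$.

The isogeny identifies the de Rham realization of $A_y$ with $V_{dR}$. The formal period map then identifies the completion of $X$ at $y$ with the completion of the Lagrangian Grassmannian at $F$.

\begin{mydef}
The germ $W_y$ is the smooth formal subscheme of $X_{\Qb}$ at $y$ given by (\ref{cell}). It has coordinates $z_1,\dots,z_d$. We also regard it as a formal subscheme of $X_n$ at $y_n$.
\end{mydef}

At a place $w$ of $\Qb$, a \emph{chart of radius $r$} for $y$ is an analytic map from the closed polydisc $|z|\le r$ to $X$ whose germ at $0$ is this parametrization of $W_y$, and which lifts to every $X_n$ with $0\mapsto y_n$.

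\begin{prop}\label{charts}\textnormal{ }
\begin{enumerate}[(i)]
\item There is $r_0>0$, independent of $\mathcal P$, such that every $y\in\Sigma$ has a chart of radius $r_0$ at every place that is archimedean or lies above a prime that is not good.
\item If $\ell$ divides $\nu(y)$, then at every place above $\ell$ the point $y$ has a chart of radius $\ell^{-3}$ with image in a residue disc of $X$.
\end{enumerate}
\end{prop}
\begin{proof}
Only finitely many places of $K$ occur in (i). At an archimedean place, $F(z)$ lies in Siegel space for small $z$. The same Siegel space uniformizes the component of $X_n$ through $y_n$, for all $y$ and $n$.

At a place above $p$, the inverse of the formal period map at $A$ converges on some polydisc. Shrink it until it lies in one residue disc of a toroidal compactification over $\Z_p$, for an auxiliary level prime to $p$. The covers of level prime to $p$ are Kummer covers along the boundary and \'etale elsewhere (\cite{FC}, IV.6). The equations of the boundary do not vanish on the polydisc, so over $\C_p$ they have roots of every order prime to $p$. Therefore the torsion of order prime to $p$ is constant on the polydisc. As $\nu(y)\ell_0$ is prime to $p$, the isogeny $A_y\to A$ and the level structures extend over it.

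For (ii), let $D_y\subset D$ be the de Rham lattices of $A_y$ and $A$. Since $\ell D\subset D_y$, we have $1+\sum z_iE_i\equiv1$ modulo $\ell^2\End(D_y)$ for $|z|\le\ell^{-3}$. The ideal $(\ell^2)$ has nilpotent divided powers. By Serre-Tate and Grothendieck-Messing theory, $F(z)$ defines a deformation of $A_y$ modulo $\ell^2$ over this polydisc. It lifts to $X_n$ because $\ell\ne\ell_0$.
\end{proof}

\subsection{Deformations with Tate tensors}

At the remaining places we need a sharp result. We use the deformation spaces of Faltings (\cite{Faltings99}, \S7), in the form given in (\cite{Kisin10}, 1.4 and 1.5). For (b) see (\cite{Kim}, Theorem 7.1.6), and for (c) see also (\cite{Kisin17}, Proposition 1.1.13).

\begin{thm}\label{FKK}
Let $\ell>2$, and let $B$ be a principally polarized abelian scheme over $\breve\Z_\ell$. Let $s$ be a finite family of Galois invariant tensors on $T_\ell B$ whose stabilizer is a connected reductive subgroup scheme of $GSp(T_\ell B)$. Then the polarized deformation space of the special fiber has a closed formal subscheme $\mathcal W\cong\operatorname{Spf}\breve\Z_\ell[[t_1,\dots,t_d]]$, with $B$ at $t=0$, satisfying the following.
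\begin{enumerate}[(a)]
\item The crystalline realizations of $s$ extend to horizontal tensors on $\mathcal W$. The Hodge filtration is split by a cocharacter of their stabilizer, and $d$ is the dimension of its orbit.
\item The tensors $s$ extend to sections of the \'etale local system on the generic fiber of $\mathcal W$.
\item A deformation $B'$ over a finite extension of $\breve\Z_\ell$ lies on $\mathcal W$ if the same crystalline tensors are the realizations of tensors $s'$ on $T_\ell B'$ with $(T_\ell B',s')\cong(T_\ell B,s)$.
\end{enumerate}
\end{thm}

Let $w$ lie above a good prime $\ell\nmid\nu(y)$. Then $A_y$ is defined over $\breve\Z_\ell$. Choose tensors $s$ defining $\mathcal M_\ell$ (\cite{Kisin10}, Proposition 1.3.2). We write $\mathcal W_{y,w}$ for the generic fiber of the resulting $\mathcal W$. It is an open unit polydisc inside the residue disc of $y$.

\begin{prop}\label{unit}
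The germ of $\mathcal W_{y,w}$ at $y$ is $W_y$, and the Jacobian determinant $\det(\partial t/\partial z)$ at $y$ is a unit. The polydisc $\mathcal W_{y,w}$ lifts to every $X_n$ through $y_n$.
\end{prop}
\begin{proof}
By compatibility, the stabilizer of the de Rham realizations of $s$ is $M_{dR}$. By (a), the period map sends the germ into $M_{dR}\cdot F$, and both are smooth of dimension $d$. The $\partial/\partial t_i$ and the $E_i$ span direct summands of the tangent lattice of $X$ with the same generic fiber, so these summands are equal. The lift exists by (b) if $\ell=\ell_0$, and by \'etaleness otherwise.
\end{proof}

\subsection{Frobenius congruences}

The next proposition is the source of the arithmetic gain. It does not require ordinary reduction.

\begin{prop}\label{frobenius}
Let $\ell\in\mathcal P$, and let $w$ lie above $v_\ell$. To the points $y\in\Sigma$ with $\ell\nmid\nu(y)$ one can attach pairwise disjoint sets $C(y)\subset\Sigma$, each with at least $\ell^d/2$ elements, such that every $y'\in C(y)$ satisfies:
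\begin{enumerate}[(i)]
\item $\nu(y')=\ell\nu(y)$;
\item $y'$ lies on $\mathcal W_{y,w}$ with $|t(y')|\le\ell^{-1/(2\ell)}$, and $y'_n$ lies on the lift through $y_n$;
\item the germ of $\mathcal W_{y,w}$ at $y'$ is $W_{y'}$, and $|\partial t_i/\partial z_j|\le\ell^3$ at $y'$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $\sigma\in\mathrm{Gal}(\Qb/K)$ be a Frobenius element at $w$. Since $v_\ell$ has degree one, the reduction of $\sigma y$ is the Frobenius twist $\bar y^{(\ell)}$ of the reduction of $y$. Let $C(y)$ consist of the points obtained from $\sigma y$ by choosing, at the prime $\ell$, a subspace $\Lambda$ transversal to the reduction of $\xi_w$. These sets are disjoint, have the required size by Lemma \ref{flags}, and satisfy (i).

Let $y'\in C(y)$, and let $\varphi:B'=A_{y'}\to B=A_{\sigma y}$ be the isogeny. The cokernel of the Hodge-Tate map $T_\ell\otimes\mathcal O_{\C_\ell}\to\omega_{B^\vee}$ is killed by $\ell^{1/(\ell-1)}$ (\cite{Fargues}, Th\'eor\`eme 3). By transversality, $T_\Lambda$ generates the same image as $T_\ell$. By functoriality, the image of $(\varphi^\vee)^*:\omega_{B'^\vee}\to\omega_{B^\vee}$ therefore contains $\ell^{1/(\ell-1)}\omega_{B^\vee}$. Under the principal polarizations $\varphi^\vee\varphi=\ell$, so $\varphi^*:\omega_B\to\omega_{B'}$ vanishes modulo $\ell^{1/2}$.

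Modulo $\ell^{1/2}$, the isogeny $\varphi$ thus factors through the relative Frobenius of $B'$. Both have degree $\ell^g$, so $B'^{(\ell)}\cong B$, compatibly with the polarizations and all level structures. Hence the Frobenius twists of $y'_n$ and $y_n$ agree modulo $\ell^{1/2}$. Taking $\ell$-th roots of coordinates, we get
\begin{equation}\label{congruence}
y'_n\equiv y_n \pmod{\ell^{1/(2\ell)}}.
\end{equation}
In particular $B'$ is a deformation of the special fiber of $A_y$, and $\varphi$ reduces to the relative Frobenius of that fiber.

View $s$ as tensors on $T_\ell B'=T_\Lambda$. By Lemma \ref{flags}(i), $(T_\Lambda,s)\cong(T_\ell,s)$. Their crystalline realizations on $B'$ are the pullbacks under Frobenius of those on $B$, which are the Frobenius twists of those on $A_y$. The latter are Frobenius invariant, so $B'$ and $A_y$ give the same crystalline tensors. Now Theorem \ref{FKK}(c) and (\ref{congruence}) prove (ii).

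The stabilizer of the horizontal tensors at $y'$ is again $M_{dR}$, by functoriality of the comparison. So the germ at $y'$ is $W_{y'}$, as in Proposition \ref{unit}. The $t_i$ extend to functions bounded by $1$ on the residue disc. Cauchy's inequality on the chart of Proposition \ref{charts}(ii) gives the bound in (iii).
\end{proof}

\section{Jets in the tower of level covers}\label{secjets}

Here we use that $M_{\ell_0}$ contains no normal $\Q$-subgroup as in $(*)$. Embed the minimal compactification of $X$ in a projective space over $\Z[1/3]$ by a power $L$ of the Hodge bundle. We also write $L$ for its pullback to the minimal compactification $X_n^*$ of $X_n$, where it is ample.

\begin{prop}\label{seshadri}
Let $y\in\Sigma$. The infimum of $(L\cdot C)/\mult_{y_n}C$, over the irreducible complex curves $C\subset X_n^*$ through $y_n$, tends to infinity with $n$.
\end{prop}
\begin{proof}
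Let $\mathcal D$ be Siegel space with its invariant K\"ahler metric, and let $h\in\mathcal D$ be the Hodge structure of $A$. The component of $X_n(\C)$ through $y_n$ is $\Gamma_n\backslash\mathcal D$, and $y_n$ is the image of $h$. The $\Gamma_n\subset Sp(V)$ form a decreasing sequence of torsion-free arithmetic groups, and $\Gamma_\infty=\bigcap\Gamma_n$ is contained in $M_{\ell_0}(\Q_{\ell_0})$.

Call a pair $(\Gamma,T)$ \emph{admissible} if $\Gamma$ is a subgroup of $\Gamma_\infty$, and $T$ is a $\Gamma$-invariant closed positive current of bidimension $(1,1)$ on $\mathcal D$ with finite mass on $\Gamma\backslash\mathcal D$ and positive Lelong number at $h$. See (\cite{Demailly}, Chapter III) for the properties of currents that we use.

\emph{Step 1: if the proposition fails, an admissible pair exists.} Take curves $C_n$ with bounded ratio, for infinitely many $n$. Up to a fixed factor, $L\cdot C_n$ is the area of $C_n\cap X_n$ \cite{Mumford}. So the currents $[C_n]/\mult_{y_n}C_n$ have bounded mass, and Lelong number $1$ at $y_n$. Every compact subset of $\Gamma_\infty\backslash\mathcal D$ embeds in $\Gamma_n\backslash\mathcal D$ for large $n$. A subsequence of the pullbacks therefore converges to a closed positive current of finite mass on $\Gamma_\infty\backslash\mathcal D$. Its Lelong number at $h$ is at least $1$, by upper semicontinuity.

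For a subgroup $\Gamma$, let $R(\Gamma)\subset Sp(V)$ be the $\Q$-group fixing all rational tensors that $\Gamma$ fixes. It also fixes all $\Gamma$-invariant tensors over any extension of $\Q$. The reductive group $M_{\ell_0}$ is defined by tensors, so $R(\Gamma)\otimes\Q_{\ell_0}\subset M_{\ell_0}$. Choose an admissible pair with $R=R(\Gamma)$ minimal. Choose a rational vector $\tau$, in a finite sum of tensor powers of $V$, whose stabilizer is $R$.

\emph{Step 2: the Hodge components of $\tau$ are constant along $T$.} For $h'\in\mathcal D$, let $\pi(h')$ be the tuple of Hodge components of $\tau$, and put $u(h')=\log(1+\|\tau\|_{h'}^2)$, using the Hodge norm. The map $\pi$ is $\Gamma$-equivariant and $u$ is $\Gamma$-invariant.

A tangent vector at $h'$ is a self-adjoint element $\eta=\eta^++\eta^-$ of the symplectic Lie algebra, with components of types $(-1,1)$ and $(1,-1)$. Along the corresponding geodesic, $u=\log(1+\|e^{-x\eta}\tau\|_{h'}^2)$. Decomposing $\tau$ into eigenvectors shows that $u$ is Lipschitz and convex, and that its second derivative at $x=0$ vanishes only if $\eta\tau=0$. Since the metric is K\"ahler, $u$ is plurisubharmonic, and a null vector of $dd^cu$ satisfies $\eta^+\tau=\eta^-\tau=0$. Then $\eta^\pm$ kill every Hodge component of $\tau$, and so $d\pi(\eta)=0$.

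The manifold $\Gamma\backslash\mathcal D$ is complete. It has compactly supported cutoff functions $\chi_j\ge0$ tending to $1$, with $\sup|d\chi_j|\to0$. As $T$ is closed of finite mass and $du$ is bounded,
$$\int\chi_j\,dd^cu\wedge T=-\int d\chi_j\wedge d^cu\wedge T\longrightarrow0 .$$
Thus $dd^cu\wedge T=0$. By positivity, the directions of $T$ are almost everywhere null vectors of $dd^cu$. It follows that $d(\psi\circ\pi)\wedge T=0$ for every smooth function $\psi$. Since $T\neq0$, it also follows that $\Lie R_\C$ contains a non-zero nilpotent element $\eta^+$.

\emph{Step 3: $R$ is normal in $G$.} For $\psi\ge0$ with $\psi(\pi(h))=1$, the current $(\psi\circ\pi)T$ is closed and positive, with the same Lelong number at $h$ as $T$. Let $\psi$ decrease to the indicator function of $\pi(h)$. The limit $T'$ is the restriction of $T$ to $\mathcal D'=\pi^{-1}(\pi(h))$. It is closed and positive, with positive Lelong number at $h$. Let $\Gamma'\subset\Gamma$ be the stabilizer of $\pi(h)$. The map $\Gamma'\backslash\mathcal D'\to\Gamma\backslash\mathcal D$ is injective, so $(\Gamma',T')$ is admissible.

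By minimality $R(\Gamma')=R$, so $R$ fixes every Hodge component of $\tau$ at $h$. It therefore fixes $h(\theta)\tau$ for all $\theta$ in the unit circle, which means that $h$ normalizes $R$. The normalizer of $R$ is a $\Q$-group, so it contains $G$. Moreover $R\subset G$, because $M_{\ell_0}\subset G\otimes\Q_{\ell_0}$. Hence $R^\circ$ is normal in $G$, and by Step 2 it is not a torus. Its derived group contradicts $(*)$.
\end{proof}

\begin{cor}\label{jets}
Given $\mathcal P$ and an integer $b\ge1$, there is $n$ such that, for all large $k$, the space $H^0(X^*_{n,\Qb},L^k)$ surjects onto the sum of the spaces of jets of order $<bk$ at the points $y_n$, for $y\in\Sigma$.
\end{cor}
\begin{proof}
For large $n$, every irreducible curve satisfies $L\cdot C\ge(b+1)\sum_y\mult_{y_n}C$. Let $\mathcal E$ be the exceptional divisor of the blow-up of the $y_n$. Then $L-(b+1)\mathcal E$ is nef, and $L-\delta\mathcal E$ is ample for small $\delta>0$. So $L-b\mathcal E$ is ample, and Serre vanishing gives the claim.
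\end{proof}

\section{The interpolation determinant}\label{secdet}

We now combine the two previous sections. We consider Taylor coefficients of order $<m$ in $d$ variables. Their number is $m^d/d!+O(m^{d-1})$, and the sum of their orders is
$$e(m)=\frac{d\,m^{d+1}}{(d+1)!}+O(m^d),\qquad e(m)\le m^{d+1}.$$
A change of coordinates with Jacobian determinant $j$ acts on them with determinant $j^{e(m)/d}$.

\subsection{A Schwarz lemma}

\begin{lem}\label{schwarz}
Fix an integer $q\ge1$ and $\rho\in|\C_\ell^\times|$ with $\rho<1$. Take $q+1$ points in the polydisc $|t|\le\rho$, and integers $m\ge m'\ge1$. Consider a square matrix whose columns are indexed by power series in $\mathcal O_{\C_\ell}[[t_1,\dots,t_d]]$. Its rows are their Taylor coefficients of order $<m$ at the first point and of order $<m'$ at the others. Its determinant $\delta$ satisfies
$$\log|\delta|\le\frac{q\,m\,m'^d}{(d+1)!}\log\rho+O_{q,\rho}(m^d).$$
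\end{lem}
\begin{proof}
Rescale $t$ so that the polydisc has radius $1$. The coefficient of a monomial of degree $i$ then has absolute value at most $\rho^i$, and the Taylor coefficients of monomials at our points are integral. In the multilinear expansion of the determinant, only terms with distinct monomials survive. The size of the matrix is $(m^d+qm'^d)/d!+O(m^{d-1})$, which bounds the sum of their degrees from below. Undoing the rescaling, we get $|\delta|\le\rho^\kappa$ with
$$\kappa=\frac d{(d+1)!}\Big((m^d+qm'^d)^{1+1/d}-m^{d+1}-qm'^{d+1}\Big)+O_q(m^d).$$
By convexity, $(m^d+qm'^d)^{1+1/d}\ge m^{d+1}+(1+1/d)\,q\,m\,m'^d$. Since $m'\le m$, the expression in parentheses is at least $q\,m\,m'^d/d$.
\end{proof}

\subsection{Proof of Theorem \ref{groups}}

Put
$$\varepsilon=\frac1{48\,(d+1)!\,[K:\Q]},\qquad m_y=m\prod_{\ell\mid\nu(y)}\frac\varepsilon\ell,\qquad m=bk .$$
We will choose first $\mathcal P$, then $b$, then $n$ as in Corollary \ref{jets}. Finally $k$ will tend to infinity through values for which all $m_y$ are integers. Set
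$$\Omega=\sum_{y\in\Sigma}m_y^{d+1},\qquad \Omega_\ell=\sum_{\ell\nmid\nu(y)}m_y^{d+1}.$$
For $\ell\in\mathcal P$, the bound $\#\mathcal L_\ell\le2\ell^d$ gives
\begin{equation}\label{weights}
\Omega-\Omega_\ell\le\frac{2\varepsilon^{d+1}}\ell\,\Omega_\ell,\qquad\text{and so}\qquad\Omega_\ell\ge\frac\Omega2 .
\end{equation}

\emph{The determinant.} Let $x_0,\dots,x_N$ be the homogeneous coordinates of the projective embedding. The ring $\bigoplus_kH^0(X^*_{n,\Q},L^k)$ is a finite module over $\Q[x_0,\dots,x_N]$. Fix homogeneous generators that are integral over $\Z[x_0,\dots,x_N]$. Trivialize $L$ at each $y$ by a coordinate that does not vanish there.

Send a section of $L^k$ to the Taylor coefficients in $z$, of order $<m_y$, of its restrictions to the $W_y$. This map is surjective by Corollary \ref{jets}. Choose sections mapping to a basis, each the product of a generator and a monomial in the $x_i$. Let $\Delta\in\Qb^\times$ be the determinant of the resulting square matrix, which has size $O_{\mathcal P}(m^d)$.

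We apply the product formula to $\Delta$. We weight the places so that those above any given place of $\Q$ have total weight $1$. The places above $v_\ell$ then have total weight $1/[K:\Q]$.

\emph{Trivializations.} At each place we estimate the rows belonging to $y$ on one of the polydiscs of Propositions \ref{charts} and \ref{unit}, lifted to $X_n$. We trivialize $L$ on that polydisc, independently of $n$. At a place above a good prime we use a coordinate $x_i$ that is a unit on the residue disc. The sections then become power series with integral coefficients. At the finitely many other places they become functions bounded by $\exp(O_{\mathcal P}(k)+O_{\mathcal P,n}(1))$.

A change of trivialization acts on the rows belonging to $y$ by a triangular matrix with diagonal entries $c^k$. The number $c$ does not depend on $n$ or $k$, and is a unit at almost all places. Hence the trivializations, the sizes of the sections and the number of terms in the determinant contribute in total at most
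\begin{equation}\label{error}
C_{\mathcal P}\,k\,m^d+o(m^{d+1}),
\end{equation}
where $C_{\mathcal P}$ is independent of $b$ and $n$. We now list the remaining contributions to $\log|\Delta|$.

\emph{Archimedean places and primes that are not good.} Cauchy's inequality on the charts of radius $r_0$ gives in total at most $C_0\Omega$, where $C_0$ does not depend on $\mathcal P$.

\emph{Good primes outside $\mathcal P$, including $\ell_0$.} In the coordinates $t$ all entries are integral, and the Jacobians are units by Proposition \ref{unit}. The contribution is at most $0$.

\emph{Primes $\ell\in\mathcal P$.} Let $w$ lie above $\ell$. Use Proposition \ref{unit} when $\ell\nmid\nu(y)$, and Proposition \ref{charts}(ii) otherwise. This gives at most $3(\Omega-\Omega_\ell)\log\ell$.

If $w$ lies above $v_\ell$, we can do better. Group the rows into blocks, one for each set $\{y\}\cup C(y)$ of Proposition \ref{frobenius} and one for each remaining point. On $\{y\}\cup C(y)$ pass to the coordinates $t$ of $\mathcal W_{y,w}$. By Proposition \ref{frobenius}(iii) this costs at most $3e(m_{y'})\log\ell$ for each $y'\in C(y)$, which is the cost already counted above. Expand $\Delta$ along the blocks. Apply Lemma \ref{schwarz} to the minors, with $\rho=\ell^{-1/(2\ell)}$, $q\ge\ell^d/2$ and $m'=\varepsilon m_y/\ell$. The contribution of $w$ is at most
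$$3(\Omega-\Omega_\ell)\log\ell-\frac{\varepsilon^d}{4(d+1)!}\cdot\frac{\log\ell}\ell\,\Omega_\ell+o(m^{d+1}).$$
By (\ref{weights}) and the choice of $\varepsilon$, the places above $\ell$ together contribute at most
$$\Big(6\varepsilon^{d+1}-\frac{\varepsilon^d}{4(d+1)!\,[K:\Q]}\Big)\frac{\log\ell}\ell\,\Omega_\ell=-6\varepsilon^{d+1}\frac{\log\ell}\ell\,\Omega_\ell\le-3\varepsilon^{d+1}\frac{\log\ell}\ell\,\Omega,$$
up to $o(m^{d+1})$.

\emph{Conclusion.} Adding these contributions to (\ref{error}), the product formula gives
$$0\le\Big(C_0-3\varepsilon^{d+1}\sum_{\ell\in\mathcal P}\frac{\log\ell}\ell\Big)\Omega+\frac{C_{\mathcal P}}b\,m^{d+1}+o(m^{d+1}).$$
The primes with a place of degree one in $K$ have positive density. So we can choose $\mathcal P$ such that the first parenthesis is at most $-1$. Then choose $b>C_{\mathcal P}$, and $n$ accordingly. Since $\Omega\ge m^{d+1}$, the right hand side is negative for large $k$. Thus $(*)$ is impossible, and Lemma \ref{reduction} proves the theorem. \qed

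\section{Applications}

We deduce the theorems of the introduction from Theorem \ref{groups}.

\subsection{Galois special subvarieties}\label{secGs}

\begin{proof}[Proof of Theorem \ref{tensors}]
The stabilizers of $t_{dR}$ and of the $t_\ell$ form a compatible system. By Theorem \ref{groups}, $G$ fixes $t_\ell$ for almost all $\ell$. Let $(h_i)$ be a basis of the Hodge tensors in the relevant tensor space, and write $t_\ell=\sum a_{i,\ell}h_{i,\ell}$ with $a_{i,\ell}\in\Q_\ell$. Applying $c_w$, we find $t_{dR}=\sum a_ih_{i,dR}$, where $a_i\in\Qb$ and $w(a_i)=a_{i,\ell}$ for every $w:\Qb\to\Qb_\ell$. An algebraic number with the same image under all these embeddings is rational. So the given tensor comes from the Hodge tensor $\sum a_ih_i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm}]
Conditions (i) and (iii) are equivalent by Theorem \ref{known}(i), and they imply that $Z$ is defined over $\Qb$ \cite{Kreutz}.

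Let $t$ be a Hodge tensor at $z\in S(\Qb)$, and let $Y\ni z$. We have $H_Y\otimes\Q_\ell\subset G_{\ell,Y}\subset G_Y\otimes\Q_\ell$ (\cite{Kreutz}, Section 1). If $H_Y$ fixes $t$, then so does $G_Y$, by the theorem of the fixed part. Hence $G_{\ell,Y}$ fixes $t$ if and only if $G_Y$ does.

If $Z$ is special, take finitely many Hodge tensors at a point of $Z(\Qb)$ whose stabilizer is $G_Z$. They are compatible Tate tensors, and by the above they cut out $Z$ for all $\ell$. Conversely, let $Z$ be Galois special. By Theorem \ref{tensors}, the tensors cutting out $Z$ are Hodge tensors. So $Z$ is maximal among the subvarieties $Y\ni z$ such that $G_Y$ fixes them. In particular no larger subvariety has generic Mumford-Tate group $G_Z$, and $Z$ is special.
\end{proof}

\subsection{The Mumford-Tate conjecture}\label{secMT}

\begin{proof}[Proof of Theorem \ref{MT}]
If $G_{\ell,Z}=G_Z\otimes\Q_\ell$ for all $\ell$, rationality follows from Theorem \ref{known}(i).

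Conversely, suppose that the groups $G_{\ell-dR,Z}$ are rational. Then the $G_{\ell,Z}$ belong to a compatible system for the fiber at $z$. By Theorem \ref{groups}, they contain $G_z$ for almost all $\ell$. They also contain $H_Z$, and $G_Z=H_Z\cdot G_z$ by the theorem of the fixed part. So $G_{\ell,Z}=G_Z\otimes\Q_\ell$ for almost all $\ell$.

Fix such an $\ell$, and a point $z'\in Z(\Qb)$ with $G_{\ell,z'}=G_{\ell,Z}$ (\cite{Kreutz}, Section 1.5). Then $G_{z'}=G_Z$, and the fiber at $z'$ satisfies the Mumford-Tate conjecture at $\ell$. By Theorem \ref{known}(iv) it does so at every prime, which gives $G_{\ell,Z}=G_Z\otimes\Q_\ell$ for all $\ell$.

Finally, assume this equality, and let $Z$ be $\ell$-Galois special. If $Y\supset Z$ and $G_Y=G_Z$, then
$$G_{\ell,Z}\subset G_{\ell,Y}\subset G_Y\otimes\Q_\ell=G_{\ell,Z},$$
so $Y=Z$. Thus $Z$ is special. Special subvarieties are absolutely special by Theorem \ref{known}(i), and absolutely special subvarieties are $\ell$-Galois special for all $\ell$ \cite{Kreutz}.
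\end{proof}

\end{document}
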